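# Canonical bases for skein algebras of closed surfaces in every Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply connected semisimple group $G$ and every closed surface of genus at least two, we construct a canonical basis of the $G$-skein module over $\mathbb Z[q^{\pm1}]$. It is characterized up to sign by bar-invariance and almost orthonormality for the Yang–Mills form. The mapping class group therefore permutes it up to sign. The same holds for surfaces with boundary, and on a disc we recover Lusztig's dual canonical basis. At $q=1$ we obtain a canonical basis of functions on the $G$-character variety.

## 1. Introduction

Let $G$ be a simply connected complex semisimple group and $A=\mathbb Z[q^{\pm1}]$. Let $\mathcal T$ be the category of tilting modules for Lusztig's integral quantum group. For a compact connected oriented surface $\Sigma$, the *skein module* $\mathrm{Sk}_A(\Sigma)$ is spanned by graphs in $\Sigma$ with edges labelled by objects of $\mathcal T$ and vertices by morphisms. The relations are isotopy and all relations of $\mathcal T$ inside discs. After adjoining a root of $q$, stacking makes it an algebra.

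For $G=SL_N$ this is the module of webs on $\Sigma$ modulo the Cautis–Kamnitzer–Morrison relations [CKM], by Elias's integral version of their theorem [E] and Lemma 2.1(a) below.

### Previous results

Mackaay and Yonezawa [MY] categorified the $SL_N$ web spaces of a disc, and the indecomposable objects give Lusztig's dual canonical basis [M]. We ask what replaces this basis on an arbitrary surface. The best previous results I know are these.

* **Rank at most two.** Multicurves give a basis for $SL_2$ [P], and non-elliptic webs give bases in rank two [SW]. Sun and Wang recently parametrized the $SL_3$ basis on closed surfaces [SuW].
* **Higher rank, small surfaces.** There is a rotation-invariant $SL_4$ web basis on discs [GPPSS]. There are $SL_N$ bases for the annulus [QR, CD] and for stated skein algebras of polygons [CHW]. Both [CD] and [CHW] describe good bases for $N>3$ as an open problem.
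* **Punctured surfaces.** Cluster theory gives theta bases for many moduli spaces of local systems [FG, GHKK, GS, DM]. It needs a puncture or a marked point.

For closed surfaces of genus at least two and simple groups of rank at least three, I know of no previous invariant basis, even at $q=1$, and no proof of freeness.

### Results

**Theorem A.** *Let $\Sigma$ have nonempty boundary, or be closed of genus at least two. Then $\mathrm{Sk}_A(\Sigma)$ has a bar involution and a symmetric $\mathbb Z((q))$-valued bilinear form, both invariant under orientation-preserving diffeomorphisms, such that*
$$\{x\in \mathrm{Sk}_A(\Sigma):\ \bar x=x,\ \langle x,x\rangle\in1+q\mathbb Z[[q]]\}=B\sqcup(-B)$$
*for an $A$-basis $B$. In particular the mapping class group permutes $B$ up to sign.*

**Theorem B.** *The module $\mathrm{Sk}_A(\Sigma)$ is free for every compact oriented surface.*

**Corollary C.** *Let $\Sigma$ be closed of genus at least two. Then $\mathbb C[\mathrm{Hom}(\pi_1\Sigma,G)]^G$ has a canonical basis, defined and permuted by the mapping class group up to sign. The skein algebra is a flat deformation of this ring and has no zero divisors.*

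The absence of zero divisors was known for punctured surfaces [BFR]. Section 7 also gives Dehn–Thurston-type parameters for $B$. We do not prove positivity of the structure constants, and for the torus we prove only freeness.

### Method

With boundary, we straighten spin networks. For a closed surface we cut along a curve and determine how annular skeins act at $q=0$. The key step is Proposition 6.1.

The characterization by almost orthonormality follows Kashiwara and Lusztig. The form generalizes the Yang–Mills measures of [BFK, FZ]. The "slack" of Section 5 is modelled on the Goncharov–Shen potential [GS], and Proposition 6.3 on the cell structure of [BN].

## 2. Algebraic input

Let $P\supset P^+$ be the weights and the dominant weights. Put $\lambda^*=-w_0\lambda$ and $\mathrm{ht}\,\lambda=(\rho,\lambda)\in\frac12\mathbb Z$, where short roots have square length 2. Write $\lambda\preceq\mu$ if $\mu-\lambda\in P^+$.

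Fix an even $D$ with $D(P,P)\subset\mathbb Z$. The field $F=\mathbb R((q^{1/D}))$ is ordered by the sign of the lowest coefficient. Give it the $q$-adic absolute value, and put $\theta=|q|^{1/D}<1$.

A positive definite form over $F$ defines an ultrametric norm $\|x\|=|\langle x,x\rangle|^{1/2}$. We write $x\approx y$ if $\|x-y\|<1$, and likewise for scalars. A family $(b_t)$ is *almost orthonormal* if $\langle b_t,b_w\rangle\approx\delta_{tw}$. Then $\|\sum c_tb_t\|=\max|c_t|$. If elements $x_t\approx\pm b_t$ lie in the span of such a family, every bounded linear map $f$ on that span satisfies
$$\|f\|_{op}=\sup_t\|f(x_t)\|.\tag{2.1}$$
Indeed $\|f(b_t)\|\le\max(\|f(x_t)\|,\theta\|f\|_{op})$.

Let $W_\lambda$ be the Weyl module over $A$ and $V_\lambda=W_\lambda\otimes F$. Its crystal is $B(\lambda)$, with highest element $\xi_\lambda$. Our $q$ is Lusztig's $v^{-1}$, and tensor factors are ordered so that Kashiwara's tensor product rule holds. We use the spherical structure with dimensions $d_\lambda\in q^{-2\mathrm{ht}\lambda}(1+q\mathbb Z[q])$. The following facts are standard.

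**Forms** [Lu, Ch. 19]. Each $V_\lambda$ has a contravariant form for which the canonical basis has Gram matrix in $1+q\,\mathrm{Mat}(\mathbb Z[q])$. Tensor products of contravariant forms are contravariant, so morphisms have adjoints $f^\dagger$. With the forms on dual modules suitably scaled, $\dagger$ is reflection of diagrams. The trace form $\langle f,g\rangle=\mathrm{tr}(g^\dagger f)$ is positive definite and rotation-invariant.

**Bar involution** [Lu, 24.1, 27.3]. Twisting modules by the bar automorphism, with tensor structure given by the quasi-$R$-matrix, is an antilinear monoidal functor defined over $A$. It preserves dimensions, hence the spherical structure. It therefore acts on skein modules over $A$ and over $\mathbb Q(q)$.

**Vertices** [Lu, 27.2, 27.3, 28.2.9]. The module $\mathrm{Hom}(W_{\lambda_1}\otimes\dots\otimes W_{\lambda_k},A)$ has a bar-invariant *dual canonical basis* with Gram matrix in $1+q\,\mathrm{Mat}(\mathbb Z[[q]])$. At $q=0$ its elements are the projections onto the trivial components of the tensor product crystal. Rotation preserves these bases up to sign. For $k=2$ we get a pairing $e_\lambda:V_{\lambda^*}\otimes V_\lambda\to F$. We call its inverse the *copairing*.

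**Tilting modules** [Lu, 27.3, 29.2–29.3; R, §4.1]. A module is tilting if it and its dual have finite filtrations by Weyl modules. Tensor products of Weyl-filtered modules are Weyl-filtered. If $Z$ and $X^*$ are Weyl-filtered, then $\mathrm{Ext}^1(Z,X)=0$.

Each $\lambda\in P^+$ has an *envelope*: a tilting module $T_\lambda\supset W_\lambda$ whose quotient is filtered by $W_\mu$ with $\mathrm{ht}\,\mu<\mathrm{ht}\,\lambda$. The dual $T_\lambda^*$ is an envelope of $\lambda^*$. We normalize its embedding so that evaluation restricts to $e_\lambda$. Over $\mathbb Z((q))$ the contravariant forms are unimodular, so tilting modules split into Weyl modules over that ring.

**Lemma 2.1.**

(a) *A module $Z$ filtered by $W_\mu$ with $\mathrm{ht}\,\mu<h$ embeds, with Weyl-filtered cokernel, in a sum $Z'$ of envelopes $T_\mu$ with $\mathrm{ht}\,\mu<h$. If $Z$ is tilting, it is a summand of $Z'$.*

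(b) *Restriction $\mathrm{Hom}(\bigotimes T_{\lambda_i},A)\to\mathrm{Hom}(\bigotimes W_{\lambda_i},A)$ is onto. Its kernel is spanned by maps in which some factor $T_{\lambda_i}$ first maps to an envelope of smaller height.*

*Proof.* Ext-vanishing gives (a), by induction on the length of the filtration. It also gives surjectivity in (b).

Suppose $f$ vanishes on $T_{\lambda_1}\otimes\dots\otimes T_{\lambda_{i-1}}\otimes W_{\lambda_i}\otimes\dots\otimes W_{\lambda_k}$. It induces a functional on the same product with $W_{\lambda_i}$ replaced by $Z=T_{\lambda_i}/W_{\lambda_i}$. Extend this to the product with $Z'$ in place $i$ and envelopes elsewhere, and subtract its pullback from $f$. The difference satisfies the hypothesis for $i+1$. Iterate. ∎

**Lemma 2.2 (straightening).** *Let $E$ be an $F$-space with a symmetric bilinear form, spanned by elements $w_\beta$ of levels $\ell(\beta)\in\frac12\mathbb N$. Let $E_{<\beta}$ be the span of those of level less than $\ell(\beta)$. Suppose that*

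1. *$\langle w_\beta,w_\gamma\rangle\in\mathbb Z((q))$;*
2. *there is an almost orthonormal family $s_\beta\in w_\beta+E_{<\beta}$.*

*Then the $w_\beta$ are independent. Suppose also that their $A$-span has an antilinear involution with $\bar w_\beta\in w_\beta+E_{<\beta}$. Then this span has a bar-invariant basis $b_\beta\in w_\beta+E_{<\beta}$ with $b_\beta\approx s_\beta$. Its only bar-invariant elements with $\langle x,x\rangle\approx1$ are the $\pm b_\beta$.*

*Proof.* By unitriangularity both families are bases, and the form is positive definite. We construct $b_\beta$ by induction on the level.

Write $\bar w_\beta-w_\beta=\sum f_\gamma b_\gamma$ in the lower basis. Then $\bar f_\gamma=-f_\gamma$, so $f_\gamma=g_\gamma-\bar g_\gamma$ with $g_\gamma\in A$. After adding $\sum g_\gamma b_\gamma$ we may assume $\bar w_\beta=w_\beta$.

Now write $w_\beta=s_\beta+\sum c_\gamma b_\gamma$, a finite sum, and pair with the $b_\gamma$ that occur. Their Gram matrix is invertible over $\mathbb Z[[q]]$, and $\langle s_\beta,b_\gamma\rangle\approx0$. So each $c_\gamma$ is $\approx$ an element of $\mathbb Z((q))$, hence $\approx$ a bar-invariant $c'_\gamma\in A$. Put $b_\beta=w_\beta-\sum c'_\gamma b_\gamma$.

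Finally, a bar-invariant element of norm 1 has bar-invariant coefficients in $\mathbb Z[q]$. These are integers, and $\langle x,x\rangle\approx1$ says that their squares sum to 1. ∎

## 3. Surfaces with boundary

Let $\Sigma$ have nonempty boundary, with finitely many marked boundary points, possibly none. Let $M=M(\Sigma;\lambda_1,\dots,\lambda_k)$ be the skein space over $F$ with incoming strands $V_{\lambda_i}$ at these points. Restriction along $W_{\lambda_i}\subset T_{\lambda_i}$ gives a map
$$\mathrm{Sk}_A(\Sigma;T_{\lambda_1},\dots,T_{\lambda_k})\longrightarrow M.$$
Its image $M_A$ is independent of the envelopes, by Ext-vanishing. A preimage of an element of $M_A$ is called a *lift*.

Choose a spine $\Gamma$ of $\Sigma$ with legs ending at the marked points. A *state* $t$ assigns a dominant weight $\lambda_e$ to each oriented internal edge and a dual canonical basis element to each vertex. Joining the vertices by copairings gives a bar-invariant *spin network* $s_t$. By the usual cutting formula for semisimple categories (see [Ki]), the $s_t$ form a basis of $M$. The *level* of $t$ is $\ell(t)=\sum_e\mathrm{ht}\,\lambda_e$.

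Define a form on $M$ as follows. Labellings of $\Gamma$ with different irreducible edge labels are orthogonal. For equal edge labels, and vertex morphisms $x_p,y_p$, put
$$\langle x,y\rangle=\prod_p\langle x_p,y_p\rangle\Big/\prod_e d_{\lambda_e}.\tag{3.1}$$
By Schur's lemma, contracting an edge between distinct vertices preserves (3.1). Any two spines are related by such contractions and their inverses [H]. So the form is intrinsic, and it is positive definite.

For arbitrary edge labels $X_e$ and $Y_e$, decomposing into irreducibles gives
$$\langle x,y\rangle=\sum_{(\psi_e)}\prod_p Z_p.\tag{3.2}$$
Here $\psi_e$ runs over an orthonormal basis of $\mathrm{Hom}(Y_e,X_e)$. The number $Z_p$ is the value of the spherical graph with $x_p$ at the north pole, $y_p^\dagger$ at the south pole, and the $\psi_e$ on the equator. The two ends of $e$ receive $\psi_e$ and its reflection.

**Theorem 3.1.** *The module $M_A$ has a bar-invariant basis $b_t\approx s_t$, with $b_t-s_t$ of lower level. The $\pm b_t$ are its only bar-invariant elements with $\langle x,x\rangle\approx1$. The kernel of the map onto $M_A$ is spanned by skeins in which some leg factors through an envelope of smaller height.*

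*Proof.* Label each edge $e$ by $T_{\lambda_e}$ and extend each vertex of $t$ by Lemma 2.1(b). This gives an integral skein $w_t$ whose image is $s_t$ plus terms of lower level.

Any integral skein can be pushed onto $\Gamma$. By Lemma 2.1(a) it is a sum of labellings whose edges carry envelopes. By Lemma 2.1(b) and induction on the level, it is a combination of the $w_t$ and of skeins with a lower leg. The latter map to zero, while the images of the $w_t$ are independent. This identifies the kernel.

In (3.1), each edge of $s_t$ together with its copairing contributes $\langle e_\lambda,e_\lambda\rangle^{-1}\in1+q\mathbb Z[[q]]$. So the $s_t$ are almost orthonormal, with Gram matrix over $\mathbb Z[[q]]$. Since tilting modules split over $\mathbb Z((q))$, the image of each $w_t$ is a $\mathbb Z((q))$-combination of spin networks. Apply Lemma 2.2. ∎

With no marked points, this proves Theorem A for surfaces with boundary.

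## 4. The form on a closed surface

Let $S$ have a distinguished boundary circle $c$ with one marked point. We draw $c$ vertically on the left and read diagrams upward. For $\varphi:Y\otimes V_\mu\to V_\mu\otimes X$, define
$$a_\varphi:\mathrm{Sk}_F(S;X)\to\mathrm{Sk}_F(S;Y)$$
by adding a loop $V_\mu$ parallel to $c$ that meets the boundary strand in the vertex $\varphi$. Sums of such maps are *annular operators*. They have three elementary properties.

* The composite $a_\varphi a_{\varphi'}$ is a sum of operators $a_{\varphi''}$ with $\|\varphi''\|_{op}\le\|\varphi\|_{op}\|\varphi'\|_{op}$. To see this, decompose the two loops orthogonally into irreducibles.
* The adjoint of an annular operator is annular. In (3.2) the loop runs along the equators, and it can be counted with either hemisphere.
* The Dehn twist about $c$ commutes with annular operators.

**Lemma 4.1.** *Let $S$ have genus $g\ge1$ and one boundary circle. For fixed $x,y$ there is a constant $C$ such that, for all $\mu$ and $\varphi$,*
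$$|\langle a_\varphi x,y\rangle|\le C\|\varphi\|_{op}|d_\mu|^{1-2g}.$$

*Proof.* Use (3.2) with a spine having one vertex and $2g$ loops. The equator is labelled $V_\mu$ and passes through $\varphi$ and through $4g$ vertices of trace norm 1. Read each of these as a map $Y'\otimes V_\mu\otimes X'\to V_\mu$. By Schur's lemma it has operator norm $|d_\mu|^{-1/2}$. The trace around the equator contributes $d_\mu$, and the rest of the graph is independent of $\mu$. The ultrametric inequality bounds the sum. ∎

Let $\Sigma$ be closed of genus $g\ge2$, and let $\Sigma^\circ$ be the complement of a disc. Let $\chi_\mu$ add a boundary loop $V_\mu$ on $\Sigma^\circ$. Define
$$\langle x,y\rangle_\Sigma=\sum_{\mu\in P^+}d_\mu\langle\chi_\mu x,y\rangle_{\Sigma^\circ}.\tag{4.1}$$
This converges by Lemma 4.1. It is symmetric, and it takes values in $\mathbb Z((q))$ on integral skeins.

It descends to $\Sigma$ by the usual handle-slide argument. Take a strand $V_\nu$ next to the loop, and insert the projector onto the $V_\kappa$-isotypic part of $V_\mu\otimes V_\nu$. Then $d_\mu$ times this diagram equals $d_\kappa$ times the diagram with loop $V_\kappa$, with the strand on the other side of the disc, and with the projector onto $V_\mu$. By Lemma 4.1, with $X=V_\nu\otimes V_\nu^*$, the terms of the double sum over $(\mu,\kappa)$ tend to zero. So we may exchange the two summations.

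Any two discs in $\Sigma$ are isotopic, so the form is diffeomorphism-invariant.

## 5. The crystal of a boundary circle

### Vertices and flips

For $v\in B(\infty)$ and a highest weight element $y$, let $vy$ be the result of applying to $y$ a word in the $\tilde f_i$ that represents $v$. Write $1$ for the highest element of $B(\infty)$, and regard $\varepsilon(v)$ and $\varepsilon^*(v)$ as dominant weights. Recall that $v\xi_\beta\ne0$ exactly when $\varepsilon^*(v)\preceq\beta$, and that $\varepsilon^*(v)=0$ only for $v=1$ [Ka].

Basis vertices $V_\alpha\otimes V_\beta\to V_\gamma$ correspond to highest weight elements $\xi_\alpha\otimes v\xi_\beta$. So they are triples $(\alpha,\beta,v)$ with
$$\varepsilon(v)\preceq\alpha,\qquad\varepsilon^*(v)\preceq\beta,\qquad\gamma=\alpha+\beta+\mathrm{wt}\,v.$$
We call $v$ the *parameter*. The vertex is *Cartan* if $v=1$.

The left corner, between $\alpha$ and $\gamma$, has *slack* $\sigma=\alpha-\varepsilon(v)$. Note that $0\preceq\sigma\preceq\gamma$. If $\sigma+\delta\succeq0$, the *shift* of this corner by $\delta\in P$ is $(\alpha+\delta,\beta,v)$. Rotating the vertex defines slack and shift at all three corners.

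**Lemma 5.1.** *The right corner of $(\alpha,\beta,v)$ has slack $(\beta-\varepsilon^*(v))^*$, and its shift by $\delta$ is $(\alpha,\beta+\delta^*,v)$. Hence shifts at different corners commute and do not change each other's slack.*

*Proof.* For dominant $\delta$, draw an arc $V_\delta$ across a corner, with the vertex on its right. Fuse it with the two adjacent edges by Cartan maps. This operation commutes with rotation up to scalars.

Follow the highest weight element at $q=0$. The operation gives $(\alpha+\delta,\beta,v)$ at the left corner and $(\alpha,\beta+\delta^*,v)$ at the right corner. The slack is the largest $\delta$ for which the vertex lies in the image. This proves the first assertion. The second follows because any two corners are the left and right corners in some rotation. ∎

From now on spines are trivalent. We orthonormalize the vertex bases without changing them modulo $\approx$, and we rescale so that the $s_t$ are exactly orthonormal. We still have $s_t\approx b_t$.

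A *flip* slides a vertex with left leg $V_\mu$ downward past another vertex. It expands
$$V_\mu\otimes V_\alpha\otimes V_\beta\to V_\mu\otimes V_\gamma\to V_{\gamma'}$$
in the maps
$$V_\mu\otimes V_\alpha\otimes V_\beta\to V_{\alpha'}\otimes V_\beta\to V_{\gamma'}.$$
The *jump* of the sliding vertex is its upper label minus its lower label. The *gain* of a term of the flip is
$$\eta=\mathrm{ht}(\alpha'-\alpha)-\mathrm{ht}(\gamma'-\gamma).$$
Put $\eta^\pm=\max(0,\pm\eta)$.

**Lemma 5.2.**

(a) *A flip coefficient with gain $\eta$ has absolute value at most $|q|^{\eta^-}$.*

(b) *Modulo $\approx$, a flip is a signed bijection of states, and its surviving term has $\eta\ge0$. Equality holds exactly when the parameter $v$ of the sliding vertex satisfies $\varepsilon^*(v)\preceq\sigma$, where $\sigma$ is the slack of the corner passed. In that case $v$ is unchanged, and the corner is shifted by the jump.*

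*Proof.* (a) The coefficient is $(d_\gamma d_{\alpha'})^{1/2}Z$, where $Z$ is a tetrahedral graph with unit vertices. For each pair $e,e'$ of opposite edges, Cauchy–Schwarz and (3.1) give $|Z|\le|d_ed_{e'}|^{-1/2}$. The pair $(\gamma,\alpha')$ bounds the coefficient by $1$. The pair $(\alpha,\gamma')$ bounds it by $|q|^{-\eta}$.

(b) At $q=0$ the flip is the associativity of crystals. Let the stationary vertex be $\xi_\alpha\otimes z$, and write $v(\xi_\alpha\otimes z)=z_1\otimes z_2$. The new sliding vertex is $\xi_\mu\otimes z_1$. So $\eta$ is the total height of the letters of $v$ that act on the second factor.

Embed $B(\alpha)$ in $B(\sigma)\otimes B(\varepsilon(z))$. Then $\xi_\alpha\otimes z=\xi_\sigma\otimes y$, where $y=\xi_{\varepsilon(z)}\otimes z$ is a highest weight element. Any $\tilde f_i$ applied to $y$ acts on $z$. So $\eta=0$ exactly when all letters act on $B(\sigma)$, that is, when $v\xi_\sigma\ne0$. In that case $z_1=v\xi_\alpha$ and $z_2=z$. ∎

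### Twisting

For the rest of this section and in Section 6, $S$ is one of the following:

* a surface of positive genus with single boundary circle $c$;
* an annulus with boundary circle $c$ and one fixed labelled point on its other boundary circle.

Write $M(\nu)$ for the skein space with label $V_\nu$ on $c$.

Take a trivalent spine $\Gamma_0$ with no leg on $c$. Attach that leg in the middle of an internal edge $e_0$, from the left, to get $\Gamma$. By *the corners* we mean the corners of $\Gamma_0$ facing $c$. For a state $t$, let $m(t)\in P^+$ be the coordinatewise minimum of their slacks. Let $j(t)$ be the height of the jump of the leg vertex.

Sliding the leg vertex downward once around $c$ computes the action of a Dehn twist $\tau$ about $c$. By Theorem 3.1, $\tau b_t=\pm b_{\tau t}$ for a permutation $\tau$ of the states. Lemma 5.2(b) describes this permutation.

Call $t$ *stable* if the jump $\lambda$ of its leg vertex is dominant and its parameter satisfies $\varepsilon^*(v)\preceq m(t)$. Then $\tau$ keeps $v$ and shifts all corners by $\lambda$, so $\tau t$ is stable.

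For any $t$, the sequence $j(\tau^nt)$ is nondecreasing and bounded, so eventually all gains vanish. From then on, each twist adds a fixed jump $\lambda$ to every slack. Slacks stay dominant, so $\lambda$ is dominant. Thus $\tau^nt$ is stable for large $n$.

Call this $\lambda$ the *type* of $t$. It is a weight of $V_\nu$, and $j(t)\le\mathrm{ht}\,\lambda$. Call $t$ *taut* if $\lambda=\nu$. Call $t$ *reduced* if its leg vertex is Cartan and $m(t)=0$. Let $R_\lambda(S)$ be the set of reduced states with boundary label $\lambda$.

Suppose that
$$r\in R_\lambda(S),\qquad\varepsilon(v)\preceq\nu,\qquad\nu+\mathrm{wt}\,v=\lambda,\qquad\varepsilon^*(v)\preceq\mu.\tag{5.1}$$
Shift all corners of $r$ by $\mu$, and replace the leg vertex by the one with leg $V_\nu$ and parameter $v$. This vertex exists, because its lower label is $\succeq$ the slack of the preceding corner, hence $\succeq\mu$. Call the resulting state $[r,\mu,v]$.

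By Lemma 5.1, every stable state $t$ has this form in exactly one way, with $\mu=m(t)$. Also $\tau[r,\mu,v]=[r,\mu+\lambda,v]$. We use this formula to extend the notation. Thus:

> Every state is uniquely of the form $[r,\mu,v]$, where the last condition in (5.1) is weakened to $\varepsilon^*(v)\preceq\mu+n\lambda$ for large $n$.

Let $N_h\subset M(\nu)$ be the span of the $b_t$ whose type has height less than $h$.

**Lemma 5.3.** *If $x\in M(\lambda)$ and $a$ is annular, then $ax$ involves only $b_t$ whose type has height at most $\mathrm{ht}\,\lambda$.*

*Proof.* Let $n_0$ be the length of the path in $\Gamma$ parallel to $c$. The twist $\tau^n$ winds a strand $V_\lambda$ along this path $n$ times. So $\tau^nax=a\tau^nx$ has level at most $nn_0\,\mathrm{ht}\,\lambda+O(1)$.

If $b_t$ occurs in $ax$ and has type $\lambda'$, then $b_{\tau^nt}$ occurs in $\tau^nax$. Its level is $nn_0\,\mathrm{ht}\,\lambda'+O(1)$. ∎

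## 6. Annular operators at $q=0$

Under the conditions (5.1), define
$$\varphi_{\mu,v}:V_\nu\otimes V_\mu\to V_{\mu+\lambda}\to V_\mu\otimes V_\lambda.$$
The first map is the coisometry with parameter $v$, and the second is the Cartan isometry.

**Proposition 6.1.** *For $\varphi:V_\nu\otimes V_\mu\to V_\mu\otimes V_\lambda$ and all states $t,w$,*
$$|\langle a_\varphi s_t,s_w\rangle|\le\|\varphi\|_{op}\,|q|^{(j(t)-j(w))/2}.$$
*If $r\in R_\lambda(S)$ and $j(w)\le\mathrm{ht}\,\lambda$, then $\langle a_{\varphi_{\mu,v}}s_r,s_w\rangle$ is $\approx\pm1$ for $w=[r,\mu,v]$, and $\approx0$ otherwise.*

*Proof.* We absorb the loop into $\Gamma$ in four steps, expanding in orthonormal networks each time. In the intermediate networks the ends of the $V_\mu$ strand count as legs, and norms are given by (3.1).

1. Let $\kappa$ be the label just above the leg vertex. There insert $\mathrm{id}=\sum u^\dagger u$, over basis coisometries $u:V_\mu\otimes V_\kappa\to V_{\tilde\kappa}$. The term for $u$ has norm $|d_{\tilde\kappa}/d_\kappa|^{1/2}=|q|^{-j_0}$, where $j_0=\mathrm{ht}(\tilde\kappa-\kappa)$.
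2. Compose $u$ and the leg vertex with $\varphi$. Re-expand so that the $V_\mu$ vertex, still called $u$, lies below the new leg vertex. The coefficients are bounded by $\|\varphi\|_{op}$. Let $\eta_*$ be the change in the height of the jump of $u$.
3. Slide $u$ downward around $c$ until it is just above $u^\dagger$. It passes each corner $k$ once, with gain $\eta_k$. If $S$ has positive genus, it also runs along the other side of $e_0$. There it passes behind the leg vertex with gain $\eta_1$, and behind $u^\dagger$ with gain $\eta_0$. For the annulus put $\eta_0=\eta_1=0$.
4. Evaluate the bigon formed by $u^\dagger$ and $u$. It vanishes unless its two outer labels agree. By the calculation in step 1, its coefficient is then at most $|q|^{j_1}$, where $j_1$ is the height of the final jump of $u$.

Call a sequence of terms leading from $t$ to $w$ a *history*. A flip of gain $\eta$ increases $\mathrm{ht}(\alpha-\gamma)$ at the stationary vertex by $\eta$. The other side of $e_0$ is traversed in the opposite direction. So passing behind a vertex on $e_0$ increases the height of its upper label minus its lower label by the gain. Therefore
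$$j(w)=j(t)-\eta_*+\eta_1,\qquad j_0-\eta_0=j_1=j_0+\eta_*+\eta_0+\eta_1+\sum_k\eta_k.$$

By Lemma 5.2(a), a history contributes at most $\|\varphi\|_{op}|q|^E$, where
$$E=-\eta_0+\eta_1^-+\sum_k\eta_k^-.$$
The two relations eliminate $\eta_0$ and $\eta_*$ and give
$$E=\eta_1^++\tfrac12\sum_k(\eta_k^++\eta_k^-)+\tfrac12\big(j(t)-j(w)\big).\tag{6.1}$$
This proves the first assertion.

Now let $t=r$, $\varphi=\varphi_{\mu,v}$ and $j(w)\le j(r)=\mathrm{ht}\,\lambda$. Consider a history whose contribution has absolute value 1. By (6.1), all corner gains vanish, $j(w)=j(r)$, and $\eta_*=\eta_1\le0$. Moreover the coefficient in step 2 survives at $q=0$.

To compute that coefficient, follow the highest weight element backward through $u$ and the Cartan leg vertex. If $u$ has parameter $v_0$, we get $\xi_\mu\otimes z\otimes z'$, where $z\otimes z'=v_0(\xi_\lambda\otimes\xi_{\kappa-\lambda})$. This survives $\varphi_{\mu,v}^\dagger$ only if $z=\xi_\lambda$, and it then becomes
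$$\xi_\nu\otimes v\xi_\mu\otimes v_0\xi_{\kappa-\lambda}.$$
The new $u$ is the component containing the last two factors. Passing to its highest element can only raise the last factor. Hence $\eta_*\ge0$.

It follows that $\eta_*=\eta_1=\eta_0=0$. The factors from steps 1 and 4 cancel, so every flip in the history survives at $q=0$ and has gain zero. By Lemmas 5.1 and 5.2, the parameter $v'$ of $u$ is constant during step 3, and $\varepsilon^*(v')\preceq m(r)=0$. So $v'=1$. Since $\eta_*=0$, also $v_0=1$.

Conversely, $v_0=1$ gives exactly one surviving history, with coefficient $\approx\pm1$. It gives the leg vertex the parameter $v$ and shifts every corner by $\mu$. ∎

Let $\mathcal A(\nu,\lambda)$ be the space $M(\nu)$ for the annulus whose other label is $\lambda^*$. Gluing with the copairing makes its elements act as annular operators $M(\lambda)\to M(\nu)$ on any $S$. We write $\|a\|$ for the norm in $\mathcal A(\nu,\lambda)$.

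The type of a state of this annulus is a weight of both $V_\nu$ and $V_\lambda$. There is exactly one reduced state of type $\lambda$. Indeed, the edge labels must be $\kappa$ and $\kappa+\lambda$, and the only corner then has slack $\kappa$, so $\kappa=0$. We call this state $\mathbf 1$. The element $s_{\mathbf 1}$ acts as a scalar $\approx\pm1$.

**Corollary 6.2.**

(a) *For $t=[r,\mu,v]$ of type $\lambda$ and $n$ large, the element $x_t=\tau^{-n}a_{\varphi_{\mu+n\lambda,v}}s_r$ satisfies $x_t\approx\pm b_t$.*

(b) *We always have $\|a_\varphi\|_{op}\le\|\varphi\|_{op}$.*

(c) *For $a\in\mathcal A(\nu,\lambda)$ we have $\|a\|_{op}\le|d_\lambda|\,\|a\|$. The induced map $M(\lambda)\to M(\nu)/N_{\mathrm{ht}\lambda}$ has norm at most $\|a\|$. It is zero unless $\lambda$ is a weight of $V_\nu$.*

*Proof.* By Lemma 5.3, $a_\varphi s_r$ involves only $b_w$ with $j(w)\le\mathrm{ht}\,\lambda$. So Proposition 6.1 gives $\|a_\varphi s_r\|\le\|\varphi\|_{op}$ and $a_{\varphi_{\mu,v}}s_r\approx\pm b_{[r,\mu,v]}$ under (5.1). This proves (a).

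Composing annular operators now gives $\|a_\varphi x_t\|\le\|\varphi\|_{op}$ for every $t$. The operator $a_\varphi$ is bounded by Proposition 6.1, because jumps are bounded. So (2.1) gives (b).

For (c), a one-vertex spine gives an orthogonal decomposition
$$\mathcal A(\nu,\lambda)=\bigoplus_\mu\mathrm{Hom}(V_\nu\otimes V_\mu,V_\mu\otimes V_\lambda),\qquad\langle a_\varphi,a_\varphi\rangle=\frac{\mathrm{tr}(\varphi^\dagger\varphi)\,\langle e_\lambda,e_\lambda\rangle}{d_\mu d_\lambda}.\tag{6.2}$$
Every summand $V_\kappa$ of $V_\mu\otimes V_\lambda$ has $|d_\kappa|\ge|d_\mu/d_\lambda|$. Hence $\|\varphi\|_{op}\le|d_\lambda|\,\|a_\varphi\|$, and (b) gives the first bound.

By (2.1), it now suffices to check the other claims when $a$ is one of the elements $x_t$ of the annulus. If $t$ has type $\lambda$, then $a$ is a scalar of absolute value 1 times some $\tau^{-n}a_{\varphi_{\mu,v}}$, and (b) applies. Otherwise $a$ factors through some $M(\lambda')$ with $\mathrm{ht}\,\lambda'<\mathrm{ht}\,\lambda$, and Lemma 5.3 applies. ∎

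We now pass from $q=0$ to the integral skein module. Let $J_h$ be the $A$-span of the integral skeins on $S$ that meet some circle parallel to $c$ in a single strand, all of whose weights have height less than $h$.

**Proposition 6.3.** *Let $t=[r,\mu,v]$ have type $\lambda$, and put $h=\mathrm{ht}\,\lambda$. Let $\tilde a$ lift $a=b_{[\mathbf 1,\mu,v]}\in\mathcal A(\nu,\lambda)$, and let $\tilde b_r$ lift $b_r$. Then $b_t$ has a lift in $\pm\tilde a\tilde b_r+J_h$.*

*Proof.* By Corollary 6.2(a) and (c), $ab_r\approx\pm b_t$ in $M(\nu)/N_h$.

The image of $\tilde a\tilde b_r$ differs from $ab_r$ by terms passing through the lower summands of $T_\lambda\otimes F$. These lie in $N_h$ by Lemma 5.3. Since $ab_r$ is bar-invariant, the coefficients of this image on the basis of $M(\nu)/N_h$ are bar-invariant Laurent polynomials. Such a polynomial is zero if it is $\approx0$.

So the image equals $\pm b_t$ plus an $A$-combination of $b_w$ whose types have height less than $h$. By induction on $h$, these $b_w$ have lifts in $J_h$. ∎

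Together with the description of the kernel in Theorem 3.1, this gives the following. In the annulus case we take the other label to be $T_\lambda^*$.

> **(S)** Modulo $J_{\mathrm{ht}\lambda}$, the module $\mathrm{Sk}_A(S;T_\lambda)$ is spanned by lifts of the taut $b_t$. It is also spanned by the elements $\tilde a\tilde b_r$, with $r\in R_\lambda(S)$ and $\tilde a$ an integral annular skein.

Proposition 6.3 and Lemma 5.3 also show that $N_h$ is the sum of the annular images of the $M(\lambda')$ with $\mathrm{ht}\,\lambda'<h$. So annular operators preserve the subspaces $N_h$.

Orthogonal projections onto infinite-dimensional subspaces need not exist over $F$. The next lemma supplies a substitute.

**Lemma 6.4.** *Let $b_t\in M(\lambda)$ be taut, let $N=N_{\mathrm{ht}\lambda}$, and let $\epsilon>0$. There is $b_t^\epsilon\in b_t+N$ with $b_t^\epsilon\approx b_t$ and $|\langle b_t^\epsilon,y\rangle|\le\epsilon\|y\|$ for all $y\in N$.*

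*Proof.* Let $\beta_\nu:V_\nu\otimes V_\lambda\to V_\lambda\otimes V_\nu$ be the braiding, and put $C_\kappa=(\kappa,\kappa+2\rho)$. The map $\beta_\nu^\dagger\beta_\nu$ is the double braiding. Choose the sign of the crossing so that it acts on a summand $V_\kappa$ by $q^{C_\lambda+C_\nu-C_\kappa}$. Then $q^{(\lambda,\nu)}\beta_\nu$ is isometric on the Cartan component and has norm less than 1 on the others.

Let $L=q^{(\lambda,\lambda)}a_{\beta_\nu}$ on each $M(\nu)$. By naturality of the braiding, $L$ commutes with all annular operators. Taking adjoints, so does $L^\dagger$. By Corollary 6.2(b), both have norm at most $|q|^{(\lambda,\lambda-\nu)}$ on $M(\nu)$.

If $\nu\ne\lambda$ is a dominant weight of $V_\lambda$, then $(\lambda,\lambda-\nu)>0$. Apply (2.1) to the non-taut $x_w\in M(\lambda)$. It shows that $L$ and $L^\dagger$ have norm at most $\theta$ on $N$.

For $r\in R_\lambda(S)$ we have $Ls_r\approx\pm a_{\varphi_{\lambda,1}}s_r\approx\pm\tau s_r$. Hence $Lb_w\approx\pm b_{\tau w}$ for every taut $w$.

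So $\Pi=L^\dagger L$ has norm at most 1 on $M(\lambda)$ and at most $\theta$ on $N$. It satisfies $\Pi b_w\approx b_w$ for taut $w$. Put
$$b'=\big(1-(1-\Pi^k)^k\big)b_t.$$
Then $b'\approx b_t$. Since $\Pi$ is self-adjoint, $|\langle b',y\rangle|\le\theta^k\|y\|$ for $y\in N$. The class of $b'-b_t$ in $M(\lambda)/N$ has norm at most $\theta^k$. Subtract from $b'$ the taut part of $b'-b_t$, and take $k$ large. ∎

## 7. Proof of Theorem A for closed surfaces

Choose a curve $c$ separating $\Sigma$ into two surfaces $S,S'$ of positive genus, and mark a point on $c$. The basis will be indexed by triples
$$\beta=(\lambda,t,r'),\qquad t\text{ a taut state of }S\text{ with label }\lambda,\quad r'\in R_{\lambda^*}(S').$$
Since $t=[r,\mu,1]$, an index consists of:

* an intersection weight $\lambda\in P^+$;
* a twist $\mu\in P$ with $\mu+n\lambda\in P^+$ for large $n$;
* a reduced state on each side of $c$.

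Give $\beta$ the level $\mathrm{ht}\,\lambda$. Let $w_\beta$ be obtained by gluing lifts of $b_t$ and $b_{r'}$ along $T_\lambda$.

**Step 1: the $w_\beta$ span over $A$.** By Lemma 2.1(a), every integral skein is a sum of skeins meeting $c$ in one strand $T_\lambda$. We induct on $h=\mathrm{ht}\,\lambda$. A skein whose part on either side lies in $J_h$ can be isotoped to one of smaller height.

By (S), we may therefore assume that the part in $S'$ is $\tilde a\tilde b_{r'}$. Push $\tilde a$ across $c$, and expand the part in $S$ by (S). This expresses the skein through the $w_\beta$ of level at most $h$.

**Step 2: a gluing formula.** Take $x\in M(S;\lambda)$, $x'\in M(S';\lambda^*)$, $y\in M(S;\nu)$ and $y'\in M(S';\nu^*)$. Write $x\cup x'$ for gluing by the copairing.

In (4.1), remove a disc centred at an unmarked point of $c$. Then $\Sigma^\circ$ consists of $S$ and $S'$ joined by a band, and the loop $\chi_\mu$ runs along the band twice. Apply (3.2) to the band. This gives a sum over an orthonormal basis $\psi$ of $\mathrm{Hom}(V_\nu\otimes V_\mu,V_\mu\otimes V_\lambda)$. The vertex $\psi$ closes up the half-loop in $S$, and its reflection closes up the half-loop in $S'$. By (6.2), the factor $d_\mu$ in (4.1) normalizes both annular elements, up to constants independent of $\mu$. We obtain
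$$\langle x\cup x',y\cup y'\rangle_\Sigma=k_{\lambda\nu}\sum_a\langle ax,y\rangle\,\langle a'x',y'\rangle.\tag{7.1}$$
Here $a$ and $a'$ run over corresponding orthonormal bases of $\mathcal A(\nu,\lambda)$ and $\mathcal A(\nu^*,\lambda^*)$. The constant $k_{\lambda\nu}$ depends only on $\lambda$ and $\nu$, and $k_{\lambda\lambda}\approx1$.

For $\lambda=\nu$, the term with $\mu=0$ is $\langle x,y\rangle\langle x',y'\rangle$ times a scalar $\approx1$. In every other term, $a'$ is orthogonal to the identity.

**Step 3: almost orthonormality.** Choose $\epsilon_\nu>0$ with
$$\epsilon_\nu\,|d_\lambda|^2\max(1,|k_{\lambda\nu}|)<1$$
for the finitely many $\lambda$ with $\mathrm{ht}\,\lambda\le\mathrm{ht}\,\nu$. Put
$$s_\beta=b_t^{\epsilon_\lambda}\cup b_{r'}^{\epsilon_\lambda}.$$
It differs from $w_\beta$ by terms of lower level. Take two such elements $x\cup x'$ and $y\cup y'$, with labels $\lambda$ and $\nu$, where $\mathrm{ht}\,\lambda\le\mathrm{ht}\,\nu$.

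Suppose $\lambda\ne\nu$. Then $ax\in N_{\mathrm{ht}\nu}$. This follows from Lemma 5.3 if the heights differ, and from Corollary 6.2(c) if they agree. So $|\langle ax,y\rangle|\le\epsilon_\nu|d_\lambda|$, while $|\langle a'x',y'\rangle|\le|d_\lambda|$. Thus (7.1) is $\approx0$.

Suppose $\lambda=\nu$. By Corollary 6.2(c), $ax$ has a taut part of norm at most 1 and a part in $N_{\mathrm{ht}\lambda}$ of norm at most $|d_\lambda|$. The latter pairs with $y$ to give $\approx0$. Hence $|\langle ax,y\rangle|\le1$.

The same argument applies on $S'$. If $x'$ and $y'$ come from reduced states $r'$ and $r''$, then $\langle a'x',y'\rangle$ is $\approx$ the coefficient of $b_{r''}$ in $a'b_{r'}$. Let $\sum c_\mu b_{[\mathbf 1,\mu,1]}$ be the taut part of $a'$. By Corollary 6.2 and Proposition 6.3,
$$a'b_{r'}\approx\sum_\mu\pm c_\mu\,b_{[r',\mu,1]}\quad\text{modulo }N_{\mathrm{ht}\lambda}.$$
Since $r''=[r'',0,1]$, its coefficient is $\approx\pm\delta_{r'r''}c_0$. If $a'$ is orthogonal to the identity, then $c_0\approx0$.

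So only the identity term of (7.1) survives, and
$$\langle x\cup x',y\cup y'\rangle_\Sigma\approx\langle x,y\rangle\langle x',y'\rangle.$$
Hence the $s_\beta$ are almost orthonormal.

**Step 4: conclusion.** By Lemma 2.2 the $w_\beta$ are independent over $F$. By Step 1 they form a basis of $\mathrm{Sk}_A(\Sigma)$. Modulo lower levels, $w_\beta$ equals the bar-invariant element $b_t\cup b_{r'}$. The rest of Lemma 2.2 now gives $B$ and its characterization. ∎

## 8. Proofs of Theorem B and Corollary C

**Theorem B.** The sphere has skein module $A$, so only the torus remains. Cut it along an essential curve $c$. By (S) and induction on height, its skein module is spanned by the closures $w_{\lambda,\mu}$ of lifts of the taut elements $b_{[\mathbf 1,\mu,1]}\in\mathcal A(\lambda,\lambda)$.

Suppose these satisfy a nontrivial relation, and let $\lambda$ have maximal height in it. After applying a power of the Dehn twist, we may assume that all $\mu$ occurring with $\lambda$ are dominant.

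Glue in a solid torus with meridian $c$ and core labelled $V_\kappa$. Take the coefficient of the core labelled $V_{\kappa+\lambda}$. Terms with $\lambda'\ne\lambda$ contribute zero.

Glue on the side for which the braidings that arise raise their first argument and lower their second. The coefficient can be computed on $\xi_\lambda\otimes\xi_\kappa$, and only the diagonal parts of these braidings contribute. So the closure of $a_\varphi\in\mathcal A(\lambda,\lambda)$ gives
$$\sum_z c_z\,\langle\varphi(\xi_\lambda\otimes z),z\otimes\xi_\lambda\rangle\,q^{\pm2(\kappa,\mathrm{wt}\,z)}.$$
Here $z$ runs over an orthonormal weight basis of the loop label. The sign is fixed, and $c_z$ is a power of $q$ independent of $\kappa$.

For a spin network of level $\ell$, only $z$ with $2\,\mathrm{ht}(\mathrm{wt}\,z)+\mathrm{ht}\,\lambda\le\ell$ contribute. Now $b_{[\mathbf 1,\mu,1]}$ is a nonzero multiple of $a_{\varphi_{\mu,1}}$ plus networks of level less than $2\,\mathrm{ht}\,\mu+\mathrm{ht}\,\lambda$. So it gives a nonzero multiple of $q^{\pm2(\kappa,\mu)}$, plus terms whose weights have smaller height. Distinct characters of $P^+$ are linearly independent, so the relation is impossible. ∎

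**Corollary C.** Morphism spaces of $\mathcal T$ commute with specialization to $q=1$, and every representation of $G$ is a summand of a specialized tilting module. So $\mathrm{Sk}_A(\Sigma)\otimes_{q=1}\mathbb C$ is the skein module of $\mathrm{Rep}\,G$.

On $\Sigma^\circ$ this is $\mathbb C[G^{2g}]^G$, by Peter–Weyl. By complete reducibility, the sliding relations span the invariants in the ideal that makes the boundary holonomy trivial. So on $\Sigma$ we get $\mathbb C[\mathrm{Hom}(\pi_1\Sigma,G)]^G$. Theorem A gives the basis and flatness.

The scheme $\mathrm{Hom}(\pi_1\Sigma,G)$ is irreducible [Li] and reduced [HSS], so this ring is a domain. Suppose $xy=0$ in the skein algebra with $x,y\ne0$. By freeness we may divide $x$ and $y$ by powers of $q^{1/D}-1$ until both specialize to nonzero functions. Their product is still zero, a contradiction. ∎
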